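\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MA}{\mathrm{MA}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The enclosure method and a Weyl law for the purely imaginary scattering poles of a convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the non-oscillating decaying modes of acoustic and electromagnetic waves outside an obstacle. Their decay rates are the purely imaginary scattering poles. In 1969 Lax and Phillips bounded the number of these poles by means of an inscribed and a circumscribed ball. We prove an asymptotic formula for every centrally symmetric convex obstacle in odd dimensions. The obstacle may be sound-soft, sound-hard or, in three dimensions, perfectly conducting. The coefficient is a complex Monge--Amp\`ere mass determined by the support function. For a strongly convex obstacle it is the volume of a region in the cotangent bundle of the boundary. For convex obstacles without symmetry we determine the growth up to a factor depending only on the dimension.

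\noindent
AMS: 35P25, 35B34, 35Q61, 32U15, 32W20
\end{abstract}

\section{Introduction}

A wave scattered by an obstacle in odd dimensions has modes which decay like $e^{-\sigma t}$ without oscillating. We study how the rates $\sigma$ are distributed and how the distribution depends on the shape of the obstacle.

We begin with the formulation. Let $n\ge3$ be odd and let $S$ be the unit sphere of $\R^n$. The obstacle $D$ is an open set which is star-shaped about the origin and has a positive Lipschitz radial function. Every bounded convex open set containing the origin is of this kind. Put $\Omega=\R^n\setminus\overline D$ and let $\nu$ be the outer unit normal of $D$. We treat three problems in $\Omega\times\R$:
\[
\begin{array}{lll}
\text{(D)} & \partial_t^2u-\Delta u=0, & u=0\ \text{on }\partial D,\\
\text{(N)} & \partial_t^2u-\Delta u=0, & \partial_\nu u=0\ \text{on }\partial D,\\
\text{(M)} & \partial_t^2u+\nabla\times\nabla\times u=0,\quad n=3,\quad & \nu\times u=0\ \text{on }\partial D.
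\end{array}
\]
The Laplace transform in time leads to $L_\tau=-\Delta+\tau^2$ in cases (D) and (N), and to $L_\tau=\nabla\times\nabla\times{}+\tau^2$ in case (M). Let $\mathcal H$ be $L^2(S)$ in the first two cases and the space of square integrable tangential fields on $S$ in the third. For $g\in\mathcal H$ and $\Re\tau>0$ the function
\[
v(x)=H_\tau g(x)=\int_Se^{\tau x\cdot\omega}g(\omega)\,d\omega
\]
solves $L_\tau v=0$ in $\R^n$. By the Lax--Milgram theorem there is a unique $w$ of finite energy such that $L_\tau w=0$ in $\Omega$ and $v+w$ satisfies the boundary condition. Take a real $\chi\in C_0^\infty(\R^n)$ equal to $1$ near $\overline D$ and define
\begin{equation}\label{T}
(T_\tau g,g')_{\mathcal H}=-\int_{\R^n}L_\tau\big((1-\chi)w\big)\cdot H_\tau\overline{g'}\,dx .
\end{equation}
The operator $T_\tau$ is independent of $\chi$, is of trace class, and is holomorphic in $\tau$. Put $Pg(\omega)=g(-\omega)$. The usual representation of the scattering matrix by the far field pattern, continued to the frequency $i\tau$, reads
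\begin{equation}\label{S}
\mathcal S(i\tau)=I+c_n\tau^{n-2}T_\tau P,\qquad c_n=\frac{(-1)^{(n+1)/2}}{2(2\pi)^{n-1}} ;
\end{equation}
see \cite{LP,Be,DZ}. We use only that $c_n$ is real and nonzero. A point $-i\tau$ with $\tau>0$ is a scattering pole exactly when $\det\mathcal S(i\tau)=0$, and its multiplicity is the order of this zero. Let $N(\sigma)$ be the number of such poles with $0<\tau\le\sigma$, counted with multiplicity.

\medskip
{\bf Problem.} Decide whether $\sigma^{1-n}N(\sigma)$ converges as $\sigma\to\infty$, and find the limit in terms of $D$.
\medskip

Lax and Phillips \cite{LP} showed that the rates depend monotonically on a star-shaped obstacle. If $D$ contains a ball of radius $R_1$ and lies in a ball of radius $R_2$, comparison with the two balls gives, in the acoustic case,
\begin{equation}\label{LPbound}
\frac{(R_1/\gamma_0)^{n-1}}{(n-1)!}\le\liminf_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}
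\le\limsup_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\frac{(R_2/\gamma_0)^{n-1}}{(n-1)!},
\end{equation}
where $\gamma_0=0.6627\ldots$. Beale \cite{Be} extended their theory to other boundary conditions and to Maxwell's equations. Vasy \cite{V} treated potentials of fixed sign. The two ends of \eqref{LPbound} meet only for a ball, and we know of no other obstacle for which the limit has been shown to exist.

Asymptotic formulae are known for some related counting functions. They cover all the poles of a ball \cite{St} and the integrated resonance count of generic potentials (see \cite{Cu} and its references). They also cover the eigenvalues created by a dissipative boundary condition \cite{Pe}, which are governed by a pseudodifferential operator on $\partial D$. The present problem is governed by an operator whose norm grows exponentially with $\tau$.

We approach it through the time domain enclosure method, in the form given by Ikehata \cite{I} for a perfect conductor. He writes an indicator function, for large real $\tau$, as the sum $J+E$ of two energies. Here $J$ is the energy of the free solution inside the obstacle and $E$ is that of the reflected solution outside. He also bounds $E$ by $J$ times a power of $\tau$ (\cite[Proposition 3.1 and Lemma 3.1]{I}). On the exponential scale the boundary value problem thus disappears, and the free solution reveals the position of the obstacle.

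Our argument has two parts.

$\bullet$ We apply this comparison to all free solutions at once. The indicator function becomes a quadratic form, and its large eigenvalues count the poles.

$\bullet$ We let the probing direction be complex. The support function of $D$ then becomes the weight of a space of holomorphic functions, in which these eigenvalues can be counted.

\subsection{Statement of the results}

Let $D$ be convex. On the complex sphere
\[
X=\{\zeta\in\C^n\,|\,\zeta\cdot\zeta=1\}\supset S
\]
consider the plurisubharmonic (psh) function
\[
h(\zeta)=\sup_{x\in D}x\cdot\Re\zeta .
\]
For $t<t_0:=\min_Sh$ define
\begin{equation}\label{env}
u_t=\sup\{u\,|\,u\text{ is psh on }X,\ u\le h\text{ on }X,\ u\le t\text{ on }S\}.
\end{equation}
Note that $t_0>0$. Write $dd^c=(i/\pi)\partial\overline\partial$, and let $\MA(u)=(dd^cu)^{n-1}/(n-1)!$ be the Monge--Amp\`ere measure of a locally bounded psh function on $X$. Set
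\begin{equation}\label{m}
m(D)=\int_S\MA(u_0).
\end{equation}
Finally, put $\kappa=1/2$ in cases (D) and (N), and $\kappa=1$ in case (M).

\begin{theorem}\label{main}
Let $D$ be a nonempty bounded convex open set with $D=-D$. Then $0<m(D)<\infty$, and in each of the three cases
\[
\lim_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}=\kappa\,m(D).
\]
\end{theorem}

No smoothness is required, so boxes and finite cylinders are included along with ellipsoids. The sound-soft and sound-hard problems have the same coefficient, and the electromagnetic coefficient is twice as large.

Without symmetry we have the following bounds.

\begin{corollary}\label{cor}
Let $D$ be star-shaped as above. Let $D_1\subset D\subset D_2$, where $D_1$ and $D_2$ satisfy the assumptions of Theorem \ref{main}. Then
\[
\kappa\,m(D_1)\le\liminf_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}
\le\limsup_{\sigma\to\infty}\frac{N(\sigma)}{\sigma^{n-1}}\le\kappa\,m(D_2).
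\]
If $D$ is convex and $-D\subset\lambda D$, both limits lie between $\kappa\,m(D_0)$ and $\lambda^{n-1}\kappa\,m(D_0)$, where $D_0=D\cap(-D)$.
\end{corollary}

The poles are invariant under translation, and $\lambda=n$ is admissible when the centroid is at the origin \cite{Sch}. Hence the ratio of these two bounds is at most $n^{n-1}$ for every convex obstacle. The corresponding ratio in \eqref{LPbound} can be arbitrarily large. We do not prove that the limit exists for an obstacle which is not convex or not symmetric.

Call $D$ \emph{strongly convex} if $\partial D$ is smooth with positive principal curvatures. In this case $m(D)$ is a volume in phase space. Identify covectors of $\partial D$ with tangent vectors, and put
\[
\zeta(x,\xi)=\sqrt{1+|\xi|^2}\,\nu_x+i\xi\in X,\qquad (x,\xi)\in T^*\partial D .
\]

\begin{theorem}\label{phase}
Let $D=-D$ be strongly convex. Then
\[
\mathcal U=\Big\{(x,\xi)\in T^*\partial D\ \Big|\ u_0(\zeta(x,\xi))<\sqrt{1+|\xi|^2}\;x\cdot\nu_x\Big\}
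\]
is a bounded open neighbourhood of the zero section, and
\[
m(D)=\frac1{(2\pi)^{n-1}}\int_{\mathcal U}dx\,d\xi .
\]
\end{theorem}

As an example, let $D$ be the ball of radius $R$. Define $r=r(\zeta)\ge0$ by $|\Re\zeta|=\cosh r$, so that $h=R\cosh r$. The rotation invariant psh functions on $X$ are the convex nondecreasing functions of $r$. Thus $u_0$ follows the tangent line from the origin to the graph of $R\cosh r$ up to the point of contact $r_0$, which solves $r_0\tanh r_0=1$. Beyond $r_0$ it equals $h$. So $\mathcal U=\{|\xi|<\sinh r_0\}$ and
\[
m(D)=\frac{2\,(R\sinh r_0)^{n-1}}{(n-1)!}.
\]
Since $1/\sinh r_0=0.6627\ldots$, we recover the constant in \eqref{LPbound}.

The complex analysis below has the following sources. The use of envelopes and contact sets in Bergman kernel asymptotics comes from Berman \cite{B} and Berman--Boucksom \cite{BB}. Bandtlow--Nivoche \cite{BN} and Finski \cite{F} used pluripotential theory to study exponentially small eigenvalues of restriction and Toeplitz operators. Proposition \ref{count} is a result of that type on the noncompact manifold $X$. Lemma \ref{dual} is a quantitative case of Ehrenpreis's fundamental principle.

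The paper is arranged as follows. Section 2 collects facts about $u_t$ and ends with the proof of Theorem \ref{phase}. Section 3 derives Theorem \ref{main} and Corollary \ref{cor} from a counting theorem for free solutions, Theorem \ref{free}. That theorem is proved in Section 4. The Appendix contains a standard Bergman kernel computation.

\section{Preliminary facts about $u_t$}

In this section $D=-D$ is convex. We use four properties of locally bounded psh functions (see \cite{BT,GZ}).

\begin{itemize}
\item[(P1)] $\MA$ is weakly continuous under locally uniform convergence.
\item[(P2)] If $u\le u'$, then $\MA(u)\le\MA(u')$ as measures on $\{u=u'\}$.
\item[(P3)] Given $u$ and a small coordinate ball $B$, there is a psh $\tilde u\ge u$ with $\tilde u=u$ outside $B$ and $\MA(\tilde u)=0$ in $B$.
\item[(P4)] If $u=u'$ outside a compact set, then $\MA(u)$ and $\MA(u')$ give the same mass to its relatively compact open neighbourhoods.
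\end{itemize}

\subsection{The envelope and its mass}

Every point of $X$ has the form $e\cosh r+ie'\sinh r$ with $e,e'$ real and orthonormal. In particular $|\zeta|\ge1$ and $h(\zeta)\ge c|\zeta|$ on $X$ for some $c>0$. The level sets of $r$ are the orbits of $SO(n)$. On the holomorphic curve
\begin{equation}\label{circle}
z\longmapsto e\cos z+e'\sin z
\end{equation}
we have $r=|\Im z|$. Put
\[
U_t=\{\zeta\in X\,|\,u_t(\zeta)<h(\zeta)\},\qquad m_t=\int_S\MA(u_t).
\]

\begin{lemma}\label{L21}
Let $t'<t<t_0$.

{\rm(i)} The function $u_t$ is psh and locally bounded. We have $0\le u_t-u_{t'}\le t-t'$, and $u_t\le t+Cr$ for $r\le1$, with $C$ locally uniform in $t$. The set $U_t$ is an open neighbourhood of $S$.

{\rm(ii)} $\MA(u_t)=0$ in $U_t\setminus S$, and $m_t$ is continuous in $t$.

{\rm(iii)} $m(\lambda D)=\lambda^{n-1}m(D)$ for $\lambda>0$, and $m(D)\le m(D')$ if $D\subset D'$.
\end{lemma}

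\begin{proof}
(i) Let $u$ be a competitor in \eqref{env}. The three lines theorem on the curves \eqref{circle} gives
\[
u\le(1-r)t+r\max_{r=1}h\qquad(r\le1).
\]
The upper regularization of $u_t$ obeys the same bound and is at most $h$. It is therefore a competitor and equals $u_t$. The constant $\min(t,0)$ is a competitor for $u_t$, and $u_t-(t-t')$ is a competitor for $u_{t'}$. Finally, $U_t$ is open because $u_t$ is upper semicontinuous.

(ii) Each point of $U_t\setminus S$ lies in a ball $B$ whose closure misses $S$ and on which $\sup_{\overline B}u_t<\inf_{\overline B}h$. By the maximum principle, the function $\tilde u$ obtained from $u_t$ by (P3) is a competitor. Hence $\tilde u=u_t$, and $\MA(u_t)=0$ in $B$.

By (i), one neighbourhood of $S$ lies in $U_s$ for all $s$ near $t$. So $m_s$ is the integral of a fixed cutoff function against $\MA(u_s)$, and (P1) gives the continuity.

(iii) Replacing $D$ by $\lambda D$ multiplies $u_0$ by $\lambda$. Enlarging $D$ increases $u_0$, while $u_0=0$ on $S$ for every $D$. Apply (P2).
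\end{proof}

\subsection{Strongly convex obstacles}

Now let $D$ be strongly convex. Write $\zeta=\alpha+i\beta\in X$, so that $\alpha\cdot\beta=0$ and $|\beta|<|\alpha|$. Let $Z$ be a complex tangent vector at $\zeta$, and let $Z^\perp$ be its component orthogonal to $\alpha$. From $Z\cdot\zeta=0$ we get
\[
|Z\cdot\alpha|=|Z^\perp\cdot\beta|\le|Z^\perp||\alpha|,
\]
so $|Z|^2\le2|Z^\perp|^2$. The Hessian of the support function at $\alpha$ is at least $c/|\alpha|$ on $\alpha^\perp$. Thus $h$ is smooth on $X$, and its Levi form satisfies
\begin{equation}\label{levi}
\partial\overline\partial h(Z,\overline Z)\ge c|Z|^2/|\zeta| .
\end{equation}

\begin{lemma}\label{L22}
Let $D$ be strongly convex and $t'<t<t_0$. Then $U_t$ is bounded, $\overline{U_t}\subset U_{t'}$, and
\begin{equation}\label{mass}
m_t=\int_{U_t}\MA(h).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1.} Take $\eta\in C_0^\infty(\C^n)$ with $\eta\ge0$ and $\eta=1$ near $0$, and put $a=\max_Sh-t$. The second derivatives of $a\eta(\zeta/R)$ are $O(R^{-2})$ and are supported where $|\zeta|\le CR$. By \eqref{levi}, the function $h-a\eta(\zeta/R)$ is psh on $X$ for large $R$. It is a competitor and equals $h$ outside a compact set. So $U_t$ is bounded.

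{\it Step 2.} We move the envelope by automorphisms, a device due to Bedford and Taylor \cite{BT0}. The function $\varphi=u_{t'}-h\le0$ has compact support. For $\delta>0$ and $\gamma\in SO(n,\C)$ put
\[
u=h+\frac{\varphi\circ\gamma}{1+\delta}
=\frac{u_{t'}\circ\gamma+\big((1+\delta)h-h\circ\gamma\big)}{1+\delta}.
\]
Let $\gamma$ be close to the identity, depending on $\delta$. By \eqref{levi} the second expression is psh near the support of $\varphi\circ\gamma$, and $u=h$ off this support. So $u$ is psh on $X$ and $u\le h$. By Lemma \ref{L21}(i), we also have $u\le t$ on $S$ if $\delta$ is small and $\gamma$ is close enough to the identity. Hence $u\le u_t$.

If $\zeta_0\notin U_{t'}$, then $u=h$ at $\gamma^{-1}\zeta_0$, so $\gamma^{-1}\zeta_0\notin U_t$. Since $SO(n,\C)$ acts transitively on $X$, these points fill a neighbourhood of $\zeta_0$. This proves $\overline{U_t}\subset U_{t'}$.

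{\it Step 3.} Let $V(t)$ be the right-hand side of \eqref{mass}. The measures $\MA(u_t)$ and $\MA(h)$ agree outside $\overline{U_t}$. By (P4) and Lemma \ref{L21}(ii),
\[
m_t=V(t)+\int_{\partial U_t}\big(\MA(h)-\MA(u_t)\big).
\]
By (P2) the last integral lies between $0$ and $\int_{\partial U_t}\MA(h)$. Together with Step 2 this gives $V(t)\le m_t\le V(t')$. Therefore $m_{t+\varepsilon}\le V(t)\le m_t$ for small $\varepsilon>0$. Since $m_t$ is continuous, \eqref{mass} follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{phase}.}
The map $(x,\xi)\mapsto\zeta(x,\xi)$ is a diffeomorphism of $T^*\partial D$ onto $X$. Its inverse is $x=\nabla h(\alpha)$, $\xi=\beta$, and it takes $\mathcal U$ to $U_0$. We have
\[
dd^ch=\frac1{2\pi}\sum_{j,k}\partial_j\partial_kh(\alpha)\,d\alpha_j\wedge d\beta_k=\frac1{2\pi}\sum_kdx_k\wedge d\xi_k .
\]
So $\MA(h)$ is $(2\pi)^{1-n}$ times the Liouville measure. Now apply Lemma \ref{L22} with $t=0$. \hfill$\Box$

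\medskip
In particular $m$ is positive for a ball. By Lemma \ref{L21}(iii) it is then positive for every $D$ in Theorem \ref{main}. It is finite because $\MA(u_0)$ is locally finite.

\section{Proof of Theorem \ref{main}}

From now on $\tau$ is real and positive. The letters $C$ and $\ell$ denote constants independent of $\tau\ge2$ and of the functions being estimated. We often use the interior estimate
\begin{equation}\label{int}
\|v\|_{H^k(D')}\le C\tau^\ell\|v\|_{L^2(D'')}\qquad\big((\Delta-\tau^2)v=0,\ D'\Subset D''\big).
\end{equation}
It also applies in case (M), where $\nabla\cdot H_\tau g=0$.

\subsection{The indicator form}

Let $\langle\cdot,\cdot\rangle_A$ be the inner product belonging to the energy
\[
\|u\|_A^2=\int_A(|\nabla u|^2+\tau^2|u|^2)\,dx,
\]
with $\nabla\times u$ in place of $\nabla u$ in case (M). Put
\[
J=\|v\|_D^2,\qquad E=\|w\|_\Omega^2 .
\]
Let $K_\tau=T_\tau$ in cases (D) and (M), and $K_\tau=-T_\tau$ in case (N). We write $K_\tau^D$ when the obstacle matters. The next proposition is the counterpart of the energy identity and estimate in \cite{I}.

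\begin{proposition}\label{JE}
We have $(K_\tau g,g)=J+E$. For every $\varepsilon>0$,
\begin{equation}\label{comp}
\|H_\tau g\|^2_{L^2(D)}\le(K_\tau g,g)\le C\tau^\ell\|H_\tau g\|^2_{L^2((1+\varepsilon)D)}\qquad(\tau\ge2).
\end{equation}
\end{proposition}

\begin{proof}
Take $\chi_1\in C_0^\infty(\R^n)$ equal to $1$ near the support of $\chi$. Integration by parts in \eqref{T} gives
\[
(T_\tau g,g)=-\langle w,\chi_1v\rangle_\Omega+\langle\chi w,v\rangle_\Omega .
\]

Consider (D) and (M). The function $w+\chi_1v$ satisfies the homogeneous boundary condition, so the first term is $E$. Extend $\chi w$ by $-v$ in $D$. The extension has compact support and is orthogonal to $v$ over $\R^n$. So the second term is $J$. Moreover, $w$ minimizes the energy among functions with its boundary data, whence $E\le\|\chi v\|_\Omega^2$.

In case (N) we have $\langle v+w,\phi\rangle_\Omega=0$ for all $\phi\in H^1(\Omega)$ of bounded support. The first term is therefore $\langle v,\chi_1v\rangle_\Omega=-J$. The second is $-\langle\chi w,w\rangle_\Omega=-E$. Furthermore, $w$ represents the functional
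\begin{equation}\label{Lam}
\Lambda_D(\phi)=-\langle v,\phi\rangle_\Omega=-\langle\chi v,\phi\rangle_\Omega+\int_\Omega L_\tau(\chi v)\overline\phi\,dx,
\end{equation}
which the last expression extends to all of $H^1(\Omega)$.

In every case $E\le C\tau^\ell\|\chi v\|_{H^2}^2$. Choose $\chi$ supported in $(1+\varepsilon)D$ and apply \eqref{int}. This gives the upper bound in \eqref{comp}. The lower bound follows from $J\ge\tau^2\|v\|_{L^2(D)}^2$.
\end{proof}

\subsection{Poles and eigenvalues}

This subsection is the comparison argument of Lax and Phillips \cite{LP}. We give it in a form which covers the three problems, Lipschitz boundaries and algebraic multiplicities. Put $A_\tau=|c_n|\tau^{n-2}K_\tau$.

\begin{lemma}\label{mono}
If $D\subset D'$, then $K_\tau^D\le K_\tau^{D'}$. Moreover, $(\partial_\tau A_\tau g,g)>0$ for all $g\ne0$.
\end{lemma}

\begin{proof}
Let $w$ be the reflected solution for $D$. We first show that
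\begin{equation}\label{layer}
(K_\tau^{D'}g,g)-(K_\tau^Dg,g)\ge\|v+w\|^2_{D'\setminus\overline D}.
\end{equation}

In cases (D) and (M), let $W$ equal $v$ in $D$ and $-w$ in $\Omega$. Define $W'$ in the same way for $D'$. The difference $W'-W$ vanishes in $D$, so it is orthogonal to $W$. The left-hand side of \eqref{layer} is thus $\|W'-W\|_{\R^n}^2$, and $W'-W=v+w$ in $D'\setminus\overline D$.

In case (N), $E$ is the maximum of $2\Re\Lambda_D(\phi)-\|\phi\|_\Omega^2$. By \eqref{Lam},
\[
\Lambda_{D'}(\phi)=\Lambda_D(\phi)+\langle v,\phi\rangle_{D'\setminus\overline D}.
\]
Using $\phi=w$ as a trial function for $D'$ and adding $\|v\|_{D'}^2$ gives \eqref{layer}.

A change of scale shows that $A_\tau=|c_n|K_1^{\tau D}$. So it suffices to work with parameter $1$, write $D$ for $\tau D$, and prove that
\[
\liminf_{\varepsilon\downarrow0}\varepsilon^{-1}\|u\|_{\Omega_\varepsilon}^2>0,\qquad u=v+w,\quad\Omega_\varepsilon=(1+\varepsilon)D\setminus\overline D .
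\]
Suppose that this fails. Take a Lipschitz function $\chi_\varepsilon$ which is $0$ in $D$ and $1$ outside $(1+\varepsilon)D$, with $|\nabla\chi_\varepsilon|\le C/\varepsilon$. For $\phi\in C_0^\infty(\R^n)$ we have $\langle u,\chi_\varepsilon\phi\rangle_\Omega=0$. Hence
\[
\Big|\int_\Omega\chi_\varepsilon u\cdot\overline{L_1\phi}\,dx\Big|
=\big|\langle\chi_\varepsilon u,\phi\rangle_\Omega-\langle u,\chi_\varepsilon\phi\rangle_\Omega\big|
\le C\varepsilon^{-1}|\Omega_\varepsilon|^{1/2}\|u\|_{\Omega_\varepsilon}.
\]
The right-hand side tends to $0$ along a sequence. So the extension of $u$ by zero solves $L_1u=0$ in $\R^n$. It is real analytic and therefore vanishes. Then $v=-w$ in $\Omega$, so $v\in L^2(\R^n)$. This forces $v=0$ and hence $g=0$.
\end{proof}

Choose the sign in $\tilde P=\pm P$ so that \eqref{S} becomes
\[
\mathcal S(i\tau)=I-A_\tau\tilde P=(\tilde P-A_\tau)\tilde P .
\]
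Let $n_D(\tau)$ be the number of eigenvalues $\ge1$ of the compact self-adjoint operator $Y_\tau=A_\tau^{1/2}\tilde PA_\tau^{1/2}$.

\begin{proposition}\label{poles}
The number $n_D(\tau)$ is nondecreasing in $D$ and in $\tau$, and
\[
N(\sigma)=n_D(\sigma)+O(1)\qquad(\sigma\to\infty).
\]
\end{proposition}

\begin{proof}
If $0\le A\le B$, then $A^{1/2}=\Gamma B^{1/2}$ with $\|\Gamma\|\le1$. Hence
\[
A^{1/2}\tilde PA^{1/2}=\Gamma B^{1/2}\tilde PB^{1/2}\Gamma^*.
\]
By the min-max principle and Lemma \ref{mono}, each positive eigenvalue of $Y_\tau$ is nondecreasing in $D$ and in $\tau$.

Let $Z=\ker(\tilde P-A_{\tau_0})$ have dimension $k$. Then $k$ is also the multiplicity of $1$ as an eigenvalue of $Y_{\tau_0}$. With respect to $Z\oplus Z^\perp$, the Schur complement of $\tilde P-A_\tau$ on $Z$ is
\[
-(\tau-\tau_0)\Pi\,\partial_\tau A_{\tau_0}\Pi+O((\tau-\tau_0)^2),
\]
where $\Pi$ is the orthogonal projection onto $Z$. Its leading coefficient is definite by Lemma \ref{mono}. So $\det\mathcal S(i\tau)$ vanishes at $\tau_0$ to order exactly $k$, and $1$ is not an eigenvalue of $Y_\tau$ for nearby $\tau\ne\tau_0$.

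The eigenvalues of $Y_\tau$ are continuous, and the positive ones are nondecreasing. Thus exactly $k$ of them pass through $1$ at $\tau_0$. It follows that $N(\sigma)=n_D(\sigma)-\lim_{\tau\downarrow0}n_D(\tau)$.
\end{proof}

\subsection{Completion of the proof}

Let $\mathcal H^\pm$ be the even and odd parts of $\mathcal H$. The following theorem involves no boundary condition. It is proved in Section 4.

\begin{theorem}\label{free}
Let $D$ be as in Theorem \ref{main} and let $a\in\R$. On each of $\mathcal H^+$ and $\mathcal H^-$, the quadratic form $\|H_\tau g\|^2_{L^2(D)}$ has
\[
(\kappa\,m(D)+o(1))\,\tau^{n-1}
\]
eigenvalues greater than $\tau^a$, as $\tau\to\infty$.
\end{theorem}

If $D=-D$, then $A_\tau$ commutes with $P$ and $Y_\tau=A_\tau\tilde P$. So $n_D(\tau)$ is the number of eigenvalues $\ge1$ of $A_\tau$ on the space $\{\tilde Pg=g\}$, which is one of $\mathcal H^\pm$. From \eqref{comp}, Theorem \ref{free} and Lemma \ref{L21}(iii) we obtain
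\[
\kappa\,m(D)\le\liminf_{\tau\to\infty}\frac{n_D(\tau)}{\tau^{n-1}}\le\limsup_{\tau\to\infty}\frac{n_D(\tau)}{\tau^{n-1}}\le(1+\varepsilon)^{n-1}\kappa\,m(D).
\]
Letting $\varepsilon\to0$ and using Proposition \ref{poles} proves Theorem \ref{main}.

The first assertion of Corollary \ref{cor} follows from $n_{D_1}\le n_D\le n_{D_2}$. For the second, $-D\subset\lambda D$ implies $\lambda\ge1$, and so $D_0\subset D\subset\lambda D_0$.

\section{Proof of Theorem \ref{free}}

In Subsections 4.1 and 4.2, $D=-D$ is strongly convex and $g$ is scalar.

Let $d\mu=|\zeta|^{-2}dA$, where $dA$ is the Euclidean volume on $X$. Up to a constant, $d\mu$ is the volume form of the nowhere vanishing holomorphic $(n-1)$-form on $X$ given by the residue of $d\zeta/(\zeta\cdot\zeta-1)$. Let $\mathcal B_\tau$ be the space of holomorphic functions on $X$ with
\[
\|f\|_\tau^2=\int_X|f|^2e^{-2\tau h}\,d\mu<\infty .
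\]
The restriction $\rho:\mathcal B_\tau\to L^2(S)$ is compact and preserves parity.

We use two theorems of complex analysis; both can be found in \cite{De}.

\begin{itemize}
\item[(H)] {\it H\"ormander's estimate on the Stein manifold $X$.} Let $\psi$ be psh with $dd^c\psi\ge\varepsilon\,dd^ch$. Let $\theta$ be a smooth $\overline\partial$-closed $(0,1)$-form of compact support. Then $\overline\partial q=\theta$ has a solution with
\[
\int_X|q|^2e^{-2\tau\psi}d\mu\le\frac{C}{\varepsilon\tau}\int_X|\theta|^2e^{-2\tau\psi}d\mu,
\]
where $|\theta|$ is measured in the metric $dd^ch$.
\item[(OT)] {\it The Ohsawa--Takegoshi theorem for $X\subset\C^n$.} There are constants $C$ and $\ell$ such that, for every continuous psh $\psi$ on $\C^n$, every holomorphic $f$ on $X$ has an entire extension $F$ with
\[
\int_{\C^n}|F|^2e^{-\psi}(1+|\zeta|^2)^{-\ell}\le C\int_X|f|^2e^{-\psi}d\mu .
\]
\end{itemize}

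Near each of its points, $X$ is a graph over a ball of fixed radius in the tangent space, with uniform bounds. Also $h$ is Lipschitz. The mean value inequality on balls of radius $c/\tau$ therefore gives
\begin{equation}\label{point}
|f(\zeta)|\le C\tau^{n-1}|\zeta|\,e^{\tau h(\zeta)}\|f\|_\tau\qquad(f\in\mathcal B_\tau,\ \zeta\in X).
\end{equation}

\subsection{From free solutions to holomorphic functions}

\begin{lemma}\label{dual}
For $0<\varepsilon<1$ and $g\in L^2(S)$,
\[
C^{-1}\|H_\tau g\|_{L^2((1-\varepsilon)D)}\le\|\rho^*g\|_\tau\le C\tau^\ell\|H_\tau g\|_{L^2((1+\varepsilon)D)} .
\]
\end{lemma}

\begin{proof}
For $\phi\in L^2((1-\varepsilon)D)$ put $f(\zeta)=\int e^{\tau x\cdot\zeta}\phi(x)\,dx$. Then $|f|\le C\|\phi\|_{L^2}e^{(1-\varepsilon)\tau h}$, so $\|f\|_\tau\le C\|\phi\|_{L^2}$. The first inequality follows from
\[
\int\phi\,\overline{H_\tau g}\,dx=\int_Sf\overline g\,d\omega=(f,\rho^*g)_\tau .
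\]

Conversely, let $\|f\|_\tau=1$. Extend $f$ to $F$ by (OT) with $\psi=2\tau h$. The mean value inequality gives
\[
|F(\zeta)|\le C\tau^n(1+|\zeta|)^\ell e^{\tau h(\zeta)}\qquad(\zeta\in\C^n).
\]
By the Paley--Wiener--Schwartz theorem, $F(\zeta)=\Theta(e^{\tau x\cdot\zeta})$ for a distribution $\Theta$ supported in $\overline D$. Since $h=0$ on $i\R^n$, the same bound gives $\|\Theta\|_{H^{-\ell-n}}\le C\tau^n$. Now
\[
(f,\rho^*g)_\tau=\int_Sf\overline g\,d\omega=\Theta\big(\overline{H_\tau g}\big).
\]
Insert a cutoff supported in $(1+\varepsilon)D$ and apply \eqref{int}. Taking the supremum over $f$ proves the second inequality.
\end{proof}

\subsection{The singular values of $\rho$}

Fix a parity. Let $\{e_j\}$ be an orthonormal basis of the corresponding part of $\mathcal B_\tau$ with $\rho^*\rho\,e_j=s_j^2e_j$ and $s_j\ge0$. Put
\[
b_\tau=\sum_j|e_j|^2e^{-2\tau h},\qquad k_\tau(t)=\#\{j\,|\,s_j>e^{\tau t}\}.
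\]
It is shown in the Appendix that, with locally uniform convergence of the densities,
\begin{equation}\label{berg}
\tau^{1-n}\,b_\tau\,d\mu\longrightarrow\tfrac12\MA(h).
\end{equation}

\begin{proposition}\label{count}
For every $t<t_0$ we have $\displaystyle\lim_{\tau\to\infty}\tau^{1-n}k_\tau(t)=\tfrac12m_t$.
\end{proposition}

\begin{proof}
{\it Step 1: the lower bound.} Let $f$ be a unit vector in the closed span of the $e_j$ with $s_j\le e^{\tau t}$. Then $\|f\|_{L^2(S)}\le e^{\tau t}$. We show that $f$ is exponentially small in $U_t$ relative to the weight.

Let $M(r)$ be the mean of $|f|^2$ over the $SO(n)$-orbit with parameter $r$. On a curve \eqref{circle}, the logarithm of this mean is subharmonic and depends only on $\Im z$. So $\log M(r)$ is convex. We have $M(0)\le Ce^{2\tau t}$, and $M(1)\le e^{C\tau}$ by \eqref{point}. Hence
\[
M(r)\le Ce^{2\tau(t+Cr)}\qquad(r\le1).
\]
Let $\varepsilon>0$. Integrate this bound over a thin tube $\{r<\delta\}$ and use the mean value inequality. For large $\tau$, uniformly in $f$, we get $|f|\le e^{\tau(t+\varepsilon)}$ on $S$. Since $h\ge c|\zeta|$, the bound \eqref{point} also gives $|f|\le e^{(1+\varepsilon)\tau h}$ on $X$ for large $\tau$.

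The psh function $\log|f|/((1+\varepsilon)\tau)$ is thus a competitor in \eqref{env} at the level $(t+\varepsilon)/(1+\varepsilon)$. By Lemma \ref{L21}(i),
\[
\log|f|\le(1+\varepsilon)\tau\,(u_t+C\varepsilon).
\]
Let $F\subset U_t$ be compact. On $F$ the function $u_t-h$ has a negative maximum. For small $\varepsilon$ we obtain $|f|e^{-\tau h}\le e^{-c\tau}$ on $F$ with $c>0$. Taking the supremum over $f$ yields
\[
\sum_{s_j\le e^{\tau t}}|e_j|^2e^{-2\tau h}\le e^{-2c\tau}\quad\text{on }F .
\]
Consequently
\[
k_\tau(t)\ge\int_F\sum_{s_j>e^{\tau t}}|e_j|^2e^{-2\tau h}d\mu\ge\int_Fb_\tau\,d\mu-o(1).
\]
Use \eqref{berg}, let $F$ exhaust $U_t$, and apply \eqref{mass}. This gives
\[
\liminf_{\tau\to\infty}\tau^{1-n}k_\tau(t)\ge m_t/2 .
\]

{\it Step 2: the upper bound.} Fix $t_2<t_1<t$. We show that the remaining $e_j$ concentrate in $U_{t_2}$. By Lemma \ref{L22} there is a smooth $\eta$ on $X$ with $0\le\eta\le1$, which vanishes near $\overline{U_{t_1}}$ and equals $1$ outside $U_{t_2}$. Put
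\[
\psi=(1-\varepsilon)u_{t_1}+\varepsilon h .
\]
Then $dd^c\psi\ge\varepsilon\,dd^ch$ and $\psi\le h$, with $\psi=h$ on the support of $\overline\partial\eta$. By Lemma \ref{L21}(i) we can fix $\varepsilon>0$, $\delta>0$ and a neighbourhood $O\subset U_{t_1}$ of $S$ so that $\psi\le t-\delta$ in $O$.

Let $s_j>e^{\tau t}$. By (H), the equation $\overline\partial q=e_j\overline\partial\eta$ has a solution with
\begin{equation}\label{q}
\int_X|q|^2e^{-2\tau h}d\mu\le\int_X|q|^2e^{-2\tau\psi}d\mu\le C/\tau .
\end{equation}
The function $f=\eta e_j-q$ belongs to $\mathcal B_\tau$. In $O$ it equals $-q$. So \eqref{q} and the mean value inequality give $\|\rho f\|\le Ce^{\tau(t-\delta)}$. The eigenvalue equation now yields
\[
|(f,e_j)_\tau|=s_j^{-2}|(\rho f,\rho e_j)|\le s_j^{-1}\|\rho f\|\le Ce^{-\delta\tau}.
\]
Combining this with \eqref{q}, we find
\[
\int_X\eta|e_j|^2e^{-2\tau h}d\mu\le C\tau^{-1/2},
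\]
uniformly in $j$. So each of these $e_j$ has mass at least $1-C\tau^{-1/2}$ in $U_{t_2}$. Summing over them gives
\[
(1-C\tau^{-1/2})\,k_\tau(t)\le\int_{U_{t_2}}b_\tau\,d\mu .
\]
The set $U_{t_2}$ is bounded, so \eqref{berg} and \eqref{mass} imply
\[
\limsup_{\tau\to\infty}\tau^{1-n}k_\tau(t)\le m_{t_2}/2 .
\]
Finally let $t_2\uparrow t$ and use Lemma \ref{L21}(ii).
\end{proof}

Since $m_t$ is continuous at $t=0$, we conclude that for every $a\in\R$
\begin{equation}\label{poly}
\#\{j\,|\,s_j>\tau^a\}=\big(\tfrac12m(D)+o(1)\big)\tau^{n-1}.
\end{equation}

\subsection{General convex sets and vector fields}

Let $D$ be as in Theorem \ref{main} and let $\varepsilon>0$ be small. By \cite{Sch} there are symmetric strongly convex sets $D'$ and $D''$ with
\[
(1-\varepsilon)D\subset D'\Subset D\Subset D''\subset(1+\varepsilon)D .
\]
Let $\rho_1$ and $\rho_2$ be the restriction operators belonging to $D'$ and $D''$. Lemma \ref{dual} gives
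\[
C^{-1}\tau^{-\ell}\|\rho_1^*g\|_\tau\le\|H_\tau g\|_{L^2(D)}\le C\|\rho_2^*g\|_\tau .
\]
An operator and its adjoint have the same nonzero singular values. Apply the min-max principle in each parity, together with \eqref{poly} and Lemma \ref{L21}(iii), and let $\varepsilon\to0$. This proves Theorem \ref{free} for scalar $g$.

Now let $n=3$. Decompose $G\in L^2(S)^3$ orthogonally as $G=g+\gamma\omega$, with $g$ tangential and $\gamma$ scalar. The field $G$ has a given parity exactly when $g$ has that parity and $\gamma$ has the opposite one. We have
\[
H_\tau G=H_\tau g+\tau^{-1}\nabla H_\tau\gamma,\qquad H_\tau\gamma=\tau^{-1}\nabla\cdot H_\tau G .
\]
By \eqref{int},
\[
\frac{\|H_\tau G\|^2_{L^2((1-\varepsilon)D)}}{C\tau^\ell}
\le\|H_\tau g\|^2_{L^2(D)}+\|H_\tau\gamma\|^2_{L^2(D)}
\le C\tau^\ell\|H_\tau G\|^2_{L^2((1+\varepsilon)D)} .
\]
Count the eigenvalues greater than $\tau^a$ in a fixed parity. The two outer forms consist of three copies of the scalar form. Their counts are therefore asymptotic to $\frac32(1\mp\varepsilon)^2m(D)\tau^2$. The middle form is a direct sum, and its scalar summand contributes $(\frac12m(D)+o(1))\tau^2$. Subtracting and letting $\varepsilon\to0$ leaves $(m(D)+o(1))\tau^2$ for the tangential summand. This completes the proof of Theorem \ref{free}.

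\section{Concluding remarks}

The boundary condition enters the proof only through Proposition \ref{JE} and Lemma \ref{mono}. This explains why one quantity $m(D)$ serves for all three problems. The following questions remain open.

$\bullet$ Does the limit exist for convex obstacles without a centre of symmetry? In that case $A_\tau$ does not commute with $P$, and the eigenvalues of $A_\tau^{1/2}\tilde PA_\tau^{1/2}$ are not determined by those of $A_\tau$.

$\bullet$ Does it exist for nonconvex star-shaped obstacles? The support function sees only the convex hull, so Lemma \ref{dual} needs a substitute.

$\bullet$ How large is the remainder? An estimate would presumably require information on the regularity of the free boundary $\partial\mathcal U$.

\section{Appendix}

We prove \eqref{berg} by the usual peak function argument (see for instance \cite{B}), keeping track of parity. The value $b_\tau(\zeta_0)$ is the maximum of $|f(\zeta_0)|^2e^{-2\tau h(\zeta_0)}/\|f\|_\tau^2$ over nonzero $f\in\mathcal B_\tau$ of the chosen parity.

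By \eqref{levi} there are holomorphic coordinates $z$ centred at $\zeta_0$ and a holomorphic polynomial $p$ such that
\[
h=\Re p(z)+\tfrac12|z|^2+O(|z|^3),\qquad d\mu=(\mu_0+O(|z|))\,dV(z).
\]
At $\zeta_0$ we have $\MA(h)=\pi^{1-n}dV$. Let $B=\{|z|<\tau^{-2/5}\}$. On $B$ we have $\tau|z|^3=o(1)$, and for large $\tau$ the ball $B$ is disjoint from its image under $\zeta\mapsto-\zeta$.

An even or odd $f$ has the same mass on these two balls. The mean value inequality for $fe^{-\tau p}$ gives
\[
\|f\|_\tau^2\ge(2-o(1))\,\mu_0\,(\pi/\tau)^{n-1}|f(\zeta_0)|^2e^{-2\tau h(\zeta_0)} .
\]
Hence $b_\tau(\zeta_0)\le(1+o(1))(\tau/\pi)^{n-1}/(2\mu_0)$.

For the reverse inequality, take a cutoff $\eta$ supported in $|z|<1$ and equal to $1$ for $|z|\le1/2$, with $0\le\eta\le1$. Let $f_0$ be the even or odd extension of $\eta(\tau^{2/5}z)e^{\tau p(z)}$. Then
\[
\|f_0\|_\tau^2=(2+o(1))\,\mu_0(\pi/\tau)^{n-1},\qquad|f_0(\zeta_0)|=e^{\tau h(\zeta_0)} .
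\]
The weighted norm of $\overline\partial f_0$ is $O(e^{-c\tau^{1/5}})$. By (H) with $\psi=h$, the equation $\overline\partial q=\overline\partial f_0$ has a solution whose weighted norm is equally small. After projection we may assume that $q$ has the parity of $f_0$. It is holomorphic in $\frac12B$, so the mean value inequality gives $|q(\zeta_0)|e^{-\tau h(\zeta_0)}=o(1)$. The function $f_0-q$ therefore attains the bound above up to a factor $1+o(1)$.

All these estimates are locally uniform in $\zeta_0$, and \eqref{berg} follows.

\begin{thebibliography}{99}

\bibitem{BN} O. F. Bandtlow and S. Nivoche, New solution of a problem of Kolmogorov on width asymptotics in holomorphic function spaces, J. Eur. Math. Soc. {\bf 24} (2022).

\bibitem{Be} J. T. Beale, Purely imaginary scattering frequencies for exterior domains, Duke Math. J. {\bf 41} (1974), 607--637.

\bibitem{BT0} E. Bedford and B. A. Taylor, The Dirichlet problem for a complex Monge--Amp\`ere equation, Invent. Math. {\bf 37} (1976), 1--44.

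\bibitem{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. {\bf 149} (1982), 1--40.

\bibitem{B} R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, Amer. J. Math. {\bf 131} (2009), 1485--1524.

\bibitem{BB} R. Berman and S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. {\bf 181} (2010), 337--394.

\bibitem{Cu} T. Cunningham, Schr\"odinger operators with generic potentials achieve maximal resonance density, arXiv:2606.09358.

\bibitem{De} J.-P. Demailly, Analytic Methods in Algebraic Geometry, International Press, 2012.

\bibitem{DZ} S. Dyatlov and M. Zworski, Mathematical Theory of Scattering Resonances, Amer. Math. Soc., 2019.

\bibitem{F} S. Finski, Small eigenvalues of Toeplitz operators, Lebesgue envelopes and Mabuchi geometry, preprint, 2025.

\bibitem{GZ} V. Guedj and A. Zeriahi, Degenerate Complex Monge--Amp\`ere Equations, Eur. Math. Soc., 2017.

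\bibitem{I} M. Ikehata, The enclosure method for inverse obstacle scattering using a single electromagnetic wave in time domain, Inverse Probl. Imaging {\bf 10} (2016), 131--163.

\bibitem{LP} P. D. Lax and R. S. Phillips, Decaying modes for the wave equation in the exterior of an obstacle, Comm. Pure Appl. Math. {\bf 22} (1969), 737--787.

\bibitem{Pe} V. Petkov, Weyl formula for the eigenvalues of the dissipative acoustic operator, Res. Math. Sci. {\bf 9} (2022).

\bibitem{Sch} R. Schneider, Convex Bodies: The Brunn--Minkowski Theory, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{St} P. Stefanov, Sharp upper bounds on the number of the scattering poles, J. Funct. Anal. {\bf 231} (2006), 111--142.

\bibitem{V} A. Vasy, Scattering poles for negative potentials, Comm. Partial Differential Equations {\bf 22} (1997), 185--194.

\end{thebibliography}

\end{document}
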